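\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\BB}{\mathbb B}
\newcommand{\KK}{\mathbb K}
\newcommand{\MM}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ot}{\mathcal O_2}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\dcb}{\delta_{\mathrm{cb}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vp}{\varepsilon}

\begin{document}

\title{Sharp perturbation theorems for nuclear C$^*$-algebras}
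\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a separable nuclear $\Cs$-algebra on a separable Hilbert space, whose unit ball lies within $\gamma<1/2$ of a $\Cs$-algebra $B$. We prove that a unitary conjugates $A$ into $B$, and that the constant $1/2$ is optimal. If the Kadison--Kastler distance is less than $1/2$, then a unitary conjugates $A$ onto $B$. For the complete distances between algebras with a common unit, both statements hold in the whole range $\gamma<1$. We also construct arbitrarily close simple separable exact $\Cs$-algebras which are not isomorphic, and show that the Hilbert space must be assumed separable.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{KK}, Kadison and Kastler defined the distance $d(A,B)$ between two operator algebras on a Hilbert space $H$ as the Hausdorff distance between their unit balls, and asked whether close algebras are unitarily conjugate. Christensen \cite{C80} introduced the one-sided version of this problem. We measure it by
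\[
\delta(A,B)=\sup\{\dist(x,B):x\in A,\ \|x\|\le1\},
\]
so that $\delta(A,B)<\gamma$ is the near inclusion usually written $A\subset_\gamma B$. The complete versions $d_\cb$ and $\dcb$ are the suprema of $d$ and $\delta$ over the pairs $(\MM_n(A),\MM_n(B))$. All four quantities are at most $1$, and $\delta\le d$.

For injective von Neumann algebras both problems were settled by 1980; see \cite{C77,C80}. Christensen, Sinclair, Smith, White and Winter \cite{CSSWW} proved that a separable nuclear $\Cs$-algebra $A$ is isomorphic to $B$ when $d(A,B)<1/420000$, and unitarily conjugate to $B$ when $d(A,B)<10^{-11}$ and $H$ is separable. Hirshberg, Kirchberg and White \cite{HKW} then obtained an abstract embedding $A\hookrightarrow B$ when $\delta(A,B)$ is below roughly $6\cdot10^{-7}$. These isomorphisms and embeddings move a prescribed finite set by an amount of order $d^{1/2}$ or $\delta^{1/2}$. Johnson's examples \cite{J} rule out uniform control on the unit ball. Our first theorem makes the embedding spatial, finds its optimal constant, and gives a linear estimate.

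\begin{introtheorem}\label{A}
Let $A$ and $B$ be $\Cs$-algebras on a separable Hilbert space, with $A$ separable and nuclear.
\begin{enumerate}
\item If $\delta(A,B)<1/2$, then there is a unitary $u\in(A\cup B)''$ with $uAu^*\subseteq B$. The constant $1/2$ is optimal, even for the existence of an abstract embedding.
\item If also $\delta(B,A)<1/2$, and in particular if $d(A,B)<1/2$, then $u$ can be chosen with $uAu^*=B$.
\end{enumerate}
In either case we can arrange that $\|uxu^*-x\|\le15\,\delta(A,B)$ for all $x$ in a given finite subset of the unit ball of $A$.
\end{introtheorem}

We deduce this from a result in which no smallness is required.

\begin{introtheorem}\label{B}
Let $A$ and $B$ be $\Cs$-algebras on a separable Hilbert space $H$, both containing $I_H$, with $A$ separable and nuclear. If $\dcb(A,B)<1$, then $uAu^*\subseteq B$ for some unitary $u\in(A\cup B)''$. If also $\dcb(B,A)<1$, then $u$ can be chosen with $uAu^*=B$. In either case we can arrange that $\|uxu^*-x\|\le5\,\dcb(A,B)$ for all $x$ in a given finite subset of the unit ball of $A$.
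\end{introtheorem}

The constant $1$ is optimal because $\dcb\le1$ for every pair. We do not determine the optimal constant for the ordinary metric in part (2) of Theorem \ref{A}. It lies in $[1/2,1]$, and in $[1/\sqrt2,1]$ for algebras containing $I_H$.

We next consider the other hypotheses. Choi and Christensen \cite{CC} found arbitrarily close non-isomorphic $\Cs$-algebras, which are not separable. Recent preprints of OpenAI prove the Kadison--Kastler conjecture for all von Neumann algebras \cite{O1}, and give arbitrarily close separable $\Cs$-algebras which are not unitarily conjugate \cite{O2}. The latter paper makes no claim about abstract isomorphism. We show that close separable $\Cs$-algebras need not be isomorphic, even if they are simple and exact.

\begin{introtheorem}\label{C}
\begin{enumerate}
\item There are a constant $C$ and simple separable exact $\Cs$-algebras $S_t$, $0\le t\le1/2$, on a separable Hilbert space, all containing the identity, with $d_\cb(S_s,S_t)\le C|s-t|$. For every $\vp>0$, the algebras $S_t$ with $t\le\vp$ fall into continuum many isomorphism classes.
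\item There are separable unital $\Cs$-algebras $B_t$, $0\le t\le1/2$, with $d_\cb(B_s,B_t)\le C|s-t|$, such that $B_t$ is exact only for $t=0$.
\item On a non-separable Hilbert space there are arbitrarily close copies of $C([0,1],\MM_{2^\infty})$ which are not unitarily conjugate.
\end{enumerate}
\end{introtheorem}

The proof of Theorem \ref{B} develops Christensen's method of averaging a Stinespring projection \cite{C77}, whose point-norm form is the basis of \cite{CSSWW}. Nuclearity lets us dilate $\id_A$ approximately to a representation $\rho$ with \emph{scalar} coefficients. The Stinespring projection $p$ is then a matrix over $A$. We approximate the symmetry $2p-1$ by a matrix over $B$ and average it against $\rho$. The result is invertible as soon as $\dcb(A,B)<1$, and it gives a projection over $B$ making an angle less than $\pi/4$ with $p$. Two such projections make an angle less than $\pi/2$, and so are equivalent. This yields an embedding which is unique up to \emph{asymptotic} unitary equivalence, and the continuous paths so obtained lead to the implementing unitary.

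Parts (1) and (2) of Theorem \ref{C} use the representations of Pytlik and Szwarc \cite{PS}. Their combination with Fell absorption and algebras of convergent sequences, and the tensor norm computation which distinguishes them, appear in \cite{O2}. We add an invariant of the abstract algebras, the passage to simple algebras, and the application to exactness. No result of \cite{O1,O2} is assumed.

Section \ref{Prelim} passes from ordinary to complete near inclusions and transfers nuclearity from $A$ to $B$. Section \ref{Avg} contains the averaging results. In Section \ref{Emb} we construct embeddings and isomorphisms, and in Section \ref{Unitary} we implement them, proving Theorems \ref{A} and \ref{B}. Theorem \ref{C} is proved in Section \ref{Ex}.

\section{Preliminaries}\label{Prelim}

We refer to \cite{BO} for standard facts about nuclearity, exactness and injectivity. The symbol $\otimes$ denotes the minimal tensor product, ucp means unital completely positive, and a symmetry is a self-adjoint unitary.

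Let $D$ be a separable unital nuclear $\Cs$-algebra, and fix a sequence $(d_j)$ which is dense in its self-adjoint contractions. By Haagerup's theorem \cite{Haa}, in the form \cite[Lemma 3.1]{CSSWW} and after a normalisation, for each $n\geq1$ there are finitely many $c_i\in D$ with $\sum c_i^*c_i=1$, $\sum\|c_i\|^2\le1+2^{-n}$ and
\[
\Big\|\sum_i(d_jc_i^*\otimes c_i-c_i^*\otimes c_id_j)\Big\|_{D\widehat\otimes D}\le2^{-n},\qquad j\le n,
\]
in the projective tensor norm. For a unital representation $\rho$ of $D$ on $L$, define ucp maps on $\BB(L)$ by $\cE_0=\id$ and $\cE_n(y)=\sum\rho(c_i)^*y\rho(c_i)$. Then, for $j\le n$,
\begin{equation}\label{avg}
\|[\cE_n(y),\rho(d_j)]\|\le2^{-n}\|y\|,\qquad
\|\cE_n(y)-y\|\le\sum_i\|c_i\|\,\|[y,\rho(c_i)]\|.
\end{equation}

We also use the distance formula of Arveson and Christensen \cite{C77b}. If $R$ is a $\Cs$-algebra on $L$ containing $I_L$, and $x\in\BB(L)$, then
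\begin{equation}\label{dist}
\dist(x,R')=\tfrac12\sup\{\|[1_k\otimes x,y]\|:k\ge1,\ y\in\MM_k(R),\ \|y\|\le1\}.
\end{equation}
Every contraction is a corner of a symmetry, so it suffices to take symmetries $y$. Let $R_1,R_2\subseteq\BB(H)$ be $\Cs$-algebras containing $I_H$, and let $\Pi$ be a unital representation of $\BB(H)$. Applying \eqref{dist} to the amplifications of $\Pi(R_1)$, and approximating $y$ by a matrix over $\Pi(R_2)$, gives
\begin{equation}\label{comm}
\dcb(\Pi(R_2)',\Pi(R_1)')\le\dcb(R_1,R_2).
\end{equation}

\begin{lemma}\label{cb}
Let $A,B\subseteq\BB(H)$ be $\Cs$-algebras, with $A$ separable and nuclear. Put $\gamma=\delta(A,B)$, $A^1=A+\mathbb CI_H$ and $B^1=B+\mathbb CI_H$. Let $c=1-2\gamma^2$ if $I_H\in A$, and $c=1-4\gamma^2$ otherwise. If $c>0$, then $\dcb(A^1,B^1)\le\sqrt{1-c^2}$.
\end{lemma}

\begin{proof}
Pass to the universal representation of $\Cs(A,B,I_H)$. By the Hahn--Banach theorem, each $x\in\MM_n(A^1)$ then has the same distance to $\MM_n(B^1)$ as to $\MM_n(B'')$.

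Let $S\in\MM_k(B')$ be a symmetry, and let $A$ act diagonally. We have $\|[S,a]\|\le2\gamma\|a\|$ for $a\in A$. By Kaplansky's theorem the same holds for $a$ in the weak closure of $A$, whose unit we call $e$. Form the maps $\cE_m$ for $D=A^1$, and let $h_0\in\MM_k(A')$ be a weak cluster point of $(\cE_m(S))_m$. Then $h=eh_0e+(1-e)S(1-e)$ is a self-adjoint contraction in $\MM_k(A')$. Sum the identity
\[
[S,a]^*[S,a]=a^*a+Sa^*aS-a^*SaS-Sa^*Sa
\]
over the elements $a=c_ie$ and $a=1-e$, and pass to the limit. This gives
\[
2-hS-Sh\le4\gamma^2+\|[S,e]\|^2.
\]
The last term is at most $4\gamma^2$, and vanishes if $e=1$. Hence $hS+Sh\ge2c$, and so $(S-ch)^2\le1-2c^2+c^2=1-c^2$. A contraction $x\in\MM_n(A^1)$ commutes with $h$ on $\mathbb C^k\otimes\mathbb C^n\otimes H$, so $\|[x,S]\|\le2\sqrt{1-c^2}$. Now apply \eqref{dist} with $R=1_n\otimes B'$.
\end{proof}

The following observation will be used twice. Let $X,Y$ be closed subspaces of a Banach space, let $\Psi$ be a contractive projection onto $X$, and suppose that $\delta(X,Y)<\kappa<1$. If $x\in X$ and $\|x-y\|\le\kappa\|x\|$, then $\|x-\Psi(y)\|\le\kappa\|x\|$. By iteration,
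\begin{equation}\label{onto}
\text{each $x\in X$ equals $\Psi(y)$ for some $y\in Y$ with }\|y\|\le\frac{2\|x\|}{1-\kappa}.
\end{equation}

\begin{lemma}\label{transfer}
Let $A,B$ be $\Cs$-algebras containing $I_H$, with $\dcb(A,B)<1$ and $\delta(B,A)<1$. If $A$ is separable and nuclear, then so is $B$.
\end{lemma}

\begin{proof}
Pass to the universal representation of $\Cs(A,B)$. The algebras $M=A''\cong A^{**}$ and $N=B''\cong B^{**}$ satisfy the same two inequalities, by Kaplansky's theorem and weak compactness. Let $\Psi:\BB(H)\to M$ be a conditional expectation. We claim that $\Psi|_N$ is injective.

If not, there is a self-adjoint contraction $y\in N$ with $\Psi(y)=0$ and with $1$ in its spectrum. For $\vp>0$, the symmetry $S=2\chi_{[1-\vp,1]}(y)-1$ satisfies $S\le y+\vp$. Fix $\gamma$ with $\delta(N,M)<\gamma<1$, and take a self-adjoint $a\in M$ with $\|S-a\|\le\gamma$. The top $\lambda$ of the spectrum of $a$ is positive. Choose a state $\phi$ on $M$ which vanishes on $(a-\lambda)^2$, and put $\omega=\phi\circ\Psi$. Then
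\[
\gamma^2\ge\omega((S-a)^2)=1-2\lambda\omega(S)+\lambda^2,
\]
so $\omega(S)\ge(1-\gamma^2+\lambda^2)/(2\lambda)\ge\sqrt{1-\gamma^2}$. But $\omega(S)\le\vp$, which is a contradiction for small $\vp$.

By \eqref{onto} at each matrix level, $\Psi|_N:N\to M$ is onto and its inverse is completely bounded. Thus $(\Psi|_N)^{-1}\circ\Psi$ is a completely bounded projection of $\BB(H)$ onto $N$. A von Neumann algebra admitting such a projection is injective \cite{CS,Pis}, so $B$ is nuclear. Finally, take a separable unital $\Cs$-subalgebra $B_0\subseteq B$ with $\delta(A,B_0)<1$. By \eqref{onto}, $\Psi(B_0'')=M$. Hence $B_0''=N$, and $B_0=B$ by the Hahn--Banach theorem.
\end{proof}

\section{Averaging paths of projections}\label{Avg}

For projections $p,q$, write $\angle(p,q)=\arcsin\|p-q\|$. Since $\|p-q\|=\max(\|(1-q)p\|,\|(1-p)q\|)$, the triangle inequality for angles between vectors shows that $\angle$ is a metric. The first lemma is a form of the Davis--Kahan $\sin2\theta$ theorem \cite{DK}.

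\begin{lemma}\label{round}
Let $p$ be a projection and $y$ a self-adjoint operator with $\|p-y\|\le\kappa/2$, where $\kappa<1$. Then $q=\chi_{(1/2,\infty)}(y)$ lies in $\Cs(y)$, and $\angle(p,q)\le\frac12\arcsin\kappa$. There is a constant $C_\kappa$ with $\|[q,x]\|\le C_\kappa\|[y,x]\|$ for all $x$.
\end{lemma}

\begin{proof}
The spectrum of $y$ is within $\kappa/2$ of $\{0,1\}$. This gives $q\in\Cs(y)$, and the Riesz integral for $q$ gives the commutator estimate. Put $T=2y-1$ and $U=(2p-1)(2q-1)$. Then $U|T|=(2p-1)T$, so $\|U|T|-1\|\le\kappa$. Let $z$ be in the spectrum of the unitary $U$. Evaluating at approximate eigenvectors shows that a positive multiple of $z$ is within $\kappa$ of $1$, so $|\arg z|\le\arcsin\kappa$. Hence $2\|p-q\|=\|U-1\|\le2\sin(\frac12\arcsin\kappa)$.
\end{proof}

For the rest of this section, $\cA$ and $\cB$ are $\Cs$-algebras on a Hilbert space $L$, not necessarily unital, and $\kappa_0<1$ satisfies
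\begin{equation}\label{half}
\dist(p,\cB)\le\kappa_0/2\quad\text{for every projection }p\in\cA.
\end{equation}
If both algebras contain $I_L$, then \eqref{half} holds with $\kappa_0=\delta(\cA,\cB)$, as we see by approximating $2p-1$. If $A$ and $B$ contain $I_H$, then it holds for $\cA=\KK(K)\otimes A$ and $\cB=\KK(K)\otimes B$ with $\kappa_0=\dcb(A,B)$. To see this, approximate $f(2p-1)f$ for large finite rank projections $f$ on $K$.

\begin{lemma}\label{chain}
Let $p,p'$ be homotopic projections in $\cA$. If $q,q'\in\cB$ are projections with $\angle(p,q)<\pi/4$ and $\angle(p',q')<\pi/4$, then $q$ and $q'$ are Murray--von Neumann equivalent in $\cB$.
\end{lemma}

\begin{proof}
Fix $\kappa\in(\kappa_0,1)$ and put $\beta=\frac12\arcsin\kappa<\pi/4$. Choose projections $p=p_0,\dots,p_m=p'$ in $\cA$ with $\angle(p_i,p_{i+1})<\pi/2-2\beta$. Lemma \ref{round} gives projections $q_i\in\cB$ with $\angle(p_i,q_i)\le\beta$. Consecutive terms of $q,q_0,\dots,q_m,q'$ make angles less than $\pi/2$. They are therefore at distance less than $1$, and so are equivalent.
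\end{proof}

Now let $\rho$ be a unital representation on $L$ of a separable unital nuclear $\Cs$-algebra $D$, with $\rho(D)\cB\subseteq\cB$. Call a bounded norm-continuous path $(x_t)_{t\ge0}$ \emph{central} if $\|[x_t,\rho(d)]\|\to0$ as $t\to\infty$, for every $d\in D$. The central paths in $\cA$ and $\cB$ form $\Cs$-algebras $\cA^c$ and $\cB^c$ under the supremum norm.

\begin{lemma}\label{central}
Let $\eta>0$ satisfy $\kappa:=\kappa_0+4\eta<1$. For every projection $p\in\cA^c$ there is a self-adjoint $y\in\cB^c$ with $\|p-y\|\le\kappa/2$. If $\|\cE_n(p_t)-p_t\|\le\eta$ whenever $t\ge n$, then we can arrange that $\|[y_t,\rho(d_j)]\|=O(2^{-t})$ for each $j$.
\end{lemma}

\begin{proof}
A partition of unity gives a continuous self-adjoint path $x_t\in\cB$ with $\|x_t-p_t\|\le\kappa_0/2+\eta$. By \eqref{avg}, there are $0<T_1<T_2<\cdots$, tending to infinity, with $\|\cE_n(p_t)-p_t\|\le\eta$ for $t\ge T_n$. Under the extra hypothesis, take $T_n=n$. Put $y_t=x_t$ for $t\le T_1$, and
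\[
y_t=(1-s)\cE_{n-1}(x_t)+s\cE_n(x_t)\quad\text{for }t=(1-s)T_n+sT_{n+1},\ 0\le s\le1.
\]
The maps $\cE_n$ are contractive and preserve $\cB$. So $y_t\in\cB$ and $\|y_t-p_t\|\le\kappa_0/2+2\eta$. The commutator estimates follow from \eqref{avg}.
\end{proof}

\begin{proposition}\label{equiv}
Let $p,p'\in\cA^c$ be orthogonal projections which are equivalent in $\cA^c$. If $q,q'\in\cB^c$ are projections with $\angle(p,q)<\pi/4$ and $\angle(p',q')<\pi/4$, then $q$ and $q'$ are equivalent in $\cB^c$.
\end{proposition}

\begin{proof}
A rotation connects $p$ to $p'$. By Lemma \ref{central}, the pair $(\cA^c,\cB^c)$ satisfies \eqref{half}, so Lemma \ref{chain} applies to it.
\end{proof}

\section{Embeddings and isomorphisms}\label{Emb}

In this section $A$ and $B$ contain $I_H$, and all $*$-homomorphisms are unital. For a Hilbert space $K$, we write $K\otimes A\subseteq\BB(H,K\otimes H)$ for the norm closure of the finite columns over $A$. An operator $x$ on $K$ is identified with $x\otimes I_H$.

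\begin{definition}
Let $D$ be separable, unital and nuclear. Two $*$-homomorphisms $\sigma:D\to A$ and $\tau:D\to B$ are \emph{linked} if there are a representation $\rho:D\to\BB(K)$ and norm-continuous paths of isometries $\zeta_t\in K\otimes A$ and $\xi_t\in K\otimes B$, $t\ge0$, such that
\[
\|\rho(d)\zeta_t-\zeta_t\sigma(d)\|\to0,\qquad\|\rho(d)\xi_t-\xi_t\tau(d)\|\to0\qquad(d\in D),
\]
and $\sup_t\angle(\zeta_t\zeta_t^*,\xi_t\xi_t^*)<\pi/4$.
\end{definition}

This relation is symmetric, and it is preserved when both maps are precomposed with a $*$-homomorphism.

\begin{lemma}\label{unique}
Suppose that $\dcb(A,B)<1$ and that $\tau,\tau':D\to B$ are both linked to $\sigma:D\to A$. Then there is a norm-continuous path of unitaries $v_t\in B$ with $v_t\tau(d)v_t^*\to\tau'(d)$ for all $d\in D$.
\end{lemma}

\begin{proof}
Let $(\rho,\zeta,\xi)$ and $(\rho',\zeta',\xi')$ be the two links, and work with $\rho\oplus\rho'$ on $K\oplus K'$. The central path $\zeta'_t\zeta_t^*$ is an equivalence between the orthogonal projections $\zeta_t\zeta_t^*$ and $\zeta'_t\zeta_t'^*$. Proposition \ref{equiv} gives a central path $w_t\in\KK(K\oplus K')\otimes B$ with $w_t^*w_t=\xi_t\xi_t^*$ and $w_tw_t^*=\xi'_t\xi_t'^*$. Take $v_t=\xi_t'^*w_t\xi_t$.
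\end{proof}

\begin{lemma}\label{column}
Let $A$ be nuclear, $Y\subseteq A$ finite and $\vp>0$. There are a representation $\rho:A\to\BB(K)$ and an isometry $\zeta\in K\otimes A$ with $\|\rho(y)\zeta-\zeta y\|<\vp$ for $y\in Y$.
\end{lemma}

\begin{proof}
Take ucp maps $\psi:A\to\MM_k$ and $\phi:\MM_k\to A$ with $\phi\psi$ close to the identity on $\{y,y^*y:y\in Y\}$. Factor the Choi matrix of $\phi$ as $\phi(e_{ij})=\sum_lb_{li}^*b_{lj}$ with $b_{lj}\in A$. The column $c=\sum_{j,l}e_j\otimes e_l\otimes b_{lj}$ satisfies $\phi(x)=c^*(x\otimes1_k)c$. Let $\psi=V^*\rho_0(\cdot)V$ be a Stinespring dilation, and put $\rho=\rho_0\otimes1_k$ and $\zeta=(V\otimes1_k)c$. Then $\zeta^*\rho(\cdot)\zeta=\phi\psi$, so
\[
|\rho(y)\zeta-\zeta y|^2=\phi\psi(y^*y)-\phi\psi(y)^*y-y^*\phi\psi(y)+y^*y
\]
is small for $y\in Y$.
\end{proof}

\begin{proposition}\label{exist}
Let $A$ be separable and nuclear, with $\dcb(A,B)<\kappa<1$, and put $\beta=\frac12\arcsin\kappa$. Then $\id_A$ is linked to a $*$-homomorphism $\theta:A\to B$, by paths with $\angle(\zeta_t\zeta_t^*,\xi_t\xi_t^*)\le\beta$.
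\end{proposition}

\begin{proof}
Put $\eta=(\kappa-\dcb(A,B))/4$, and fix an integer $m$ with $2\beta+\pi/(2m)<\pi/2$. For $k\ge0$, take $\rho_k$, $K_k$ and $\zeta^{(k)}$ from Lemma \ref{column}. Put $K=\bigoplus K_k$, $\rho=\bigoplus\rho_k$, and
\[
\zeta_t=\cos(\pi s/2)\,\zeta^{(k)}+\sin(\pi s/2)\,\zeta^{(k+1)}\quad\text{for }t=m(k+s),\ 0\le s\le1.
\]
Write $p_t=\zeta_t\zeta_t^*$. Then $\angle(p_t,p_n)\le\pi/(2m)$ for $t\in[n,n+1]$. We choose $\zeta^{(k)}$ to intertwine, with sufficiently small error, the elements $d_1,\dots,d_k$, the elements defining $\cE_1,\dots,\cE_{m(k+1)}$, and their adjoints. This ensures that $\rho(a)\zeta_t-\zeta_ta\to0$ for $a\in A$, and that $\|\cE_n(p_t)-p_t\|\le\eta$ whenever $t\ge n$. Lemmas \ref{central} and \ref{round} give a central path of projections $q_t\in\KK(K)\otimes B$ with
\[
\angle(p_t,q_t)\le\beta,\qquad\|[q_t,\rho(d_j)]\|=O(2^{-t})\quad\text{for each }j.
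\]

Let $f$ be a rank one projection on $K_1$. A rotation connects $p_0$ to $f\otimes1$ in $\KK(K)\otimes A$. By Lemma \ref{chain}, $q_0$ is equivalent to $f\otimes1$ in $\KK(K)\otimes B$. So there is an isometry $\xi_0\in K\otimes B$ with $\xi_0\xi_0^*=q_0$. For $t\in[n,n+1]$ we have $\angle(q_t,q_n)\le2\beta+\pi/(2m)<\pi/2$. We can therefore define inductively
\[
\xi_t=q_t\xi_nh_t^{-1/2},\qquad h_t=\xi_n^*q_t\xi_n,\qquad t\in(n,n+1],
\]
where the $h_t$ are uniformly bounded below. This gives a continuous path of isometries in $K\otimes B$ with $\xi_t\xi_t^*=q_t$.

Define ucp maps $\phi_t=\xi_t^*\rho(\cdot)\xi_t:A\to B$. Fix $a=d_j$, and write $\vp_t=\|[q_t,\rho(a)]\|$. Then $\|\rho(a)\xi_t-\xi_t\phi_t(a)\|\le\vp_t$. For $t\in(n,n+1]$ it follows that $\|[h_t,\phi_n(a)]\|\le2\vp_n+\vp_t$. By holomorphic functional calculus, the same bound holds for $h_t^{-1/2}$, up to a uniform constant. Hence
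\[
\|\phi_t(a)-\phi_n(a)\|\le\|\rho(a)\xi_t-\xi_t\phi_n(a)\|=O(2^{-n}).
\]
So $\phi_t$ converges pointwise in norm to a ucp map $\theta:A\to B$, and $\rho(a)\xi_t-\xi_t\theta(a)\to0$ for all $a\in A$. This relation forces $\theta$ to be multiplicative.
\end{proof}

\begin{lemma}\label{estimate}
In Proposition \ref{exist}, suppose that $\kappa\le1/2$. For each finite subset $X$ of the unit ball of $A$ and each $\vp>0$, there is a unitary $w\in B$ with $\|w^*\theta(x)w-x\|\le\frac92\kappa+\vp$ for $x\in X$.
\end{lemma}

\begin{proof}
For large $t$, the operator $g=\xi_t^*\zeta_t$ satisfies $\|\theta(x)g-gx\|\le\vp$ for $x\in X$. It is invertible and $\cos\beta\le|g|\le1$. So it is within $1-\cos\beta\le\sin^2\beta\le\kappa^2/2\le\kappa/4$ of a unitary. Approximating $\zeta_t$ by a column over $B$ gives $b\in B$ with $\|b-g\|\le\kappa$. Then $b$ is within $5\kappa/4<1$ of a unitary. Hence $b$ is invertible, and its unitary polar part $w\in B$ satisfies $\|b-w\|\le5\kappa/4$. Thus $\|g-w\|\le9\kappa/4$, which gives the result.
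\end{proof}

The next proof is a path version of the one-sided Elliott intertwining \cite[Section 2.3]{Ror}; compare \cite{Sz}.

\begin{proposition}\label{iso}
Let $A$ and $B$ be separable and nuclear, with $\dcb(A,B)<1$ and $\dcb(B,A)<1$. Let $\theta:A\to B$ be linked to $\id_A$. Then there is a norm-continuous path of unitaries $z_t\in B$ such that $\ad(z_t)\circ\theta$ converges pointwise in norm to an isomorphism of $A$ onto $B$.
\end{proposition}

\begin{proof}
Let $\theta':B\to A$ be linked to $\id_B$. Then $\theta'\theta$ and $\id_A$ are both linked to $\theta$, while $\theta\theta'$ and $\id_B$ are both linked to $\theta'$. Lemma \ref{unique} gives unitary paths $v_t\in A$ and $v'_t\in B$ with $\ad(v_t)\theta'\theta\to\id_A$ and $\ad(v'_t)\theta\theta'\to\id_B$. In particular $\theta$ is injective. Put $y_t=v'_t\theta(v_t)^*$. Then
\[
y_t^*by_t-\theta(v_t\theta'(b)v_t^*)\to0,\qquad b\in B.
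\]
So $\dist(y_t^*by_t,\theta(A))\to0$ for $b\in B$, and $[y_t,\theta(a)]\to0$ for $a\in A$.

Fix dense sequences $(a_j)$ in $A$ and $(b_j)$ in $B$, and start with $z_0=1$ and $X_0=\emptyset$. Suppose that $z_n$ and a finite set $X_n\subseteq A$ are given. Choose $T$ with $\|[y_t,\theta(x)]\|<2^{-n-1}$ for $t\ge T$ and $x\in X_n$. Continue the path along $z_ny_T^*y_t$, $T\le t\le T'$, reparametrised to $[n,n+1]$. For large $T'$, there are $x_1,\dots,x_n\in A$ with $\|z_{n+1}^*b_jz_{n+1}-\theta(x_j)\|<2^{-n}$ for $j\le n$. Let $X_{n+1}=X_n\cup\{x_1,\dots,x_n,a_{n+1}\}$.

On $[n,n+1]$, the map $\ad(z_t)\theta$ stays within $2^{-n}$ of $\ad(z_n)\theta$ on $X_n$. It therefore converges to an injective $*$-homomorphism $\alpha$. The elements chosen at stage $n$ satisfy $\|\alpha(x_j)-b_j\|\le2^{-n+1}$, so $\alpha$ is onto.
\end{proof}

\section{Unitary equivalence}\label{Unitary}

We first compare $\theta$ with a spatial embedding of $A$ into $B''$.

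\begin{proposition}\label{vN}
Let $\theta$ be as in Proposition \ref{exist}. There are a unitary $v\in(A\cup B)''$ with $vAv^*\subseteq B''$, and a norm-continuous path of unitaries $u_t\in B''$, such that $u_t\theta(a)u_t^*\to vav^*$ for $a\in A$. If $\dcb(B,A)<1$, then $vA''v^*=B''$.
\end{proposition}

\begin{proof}
Keep the notation of the proof of Proposition \ref{exist}. Since $A'$ is injective, there is a conditional expectation $E:\BB(H)\to A'$. Let $E=\zeta^*\Pi(\cdot)\zeta$ be its minimal Stinespring dilation, on a space $L_\infty$. Then $\Pi(y)\zeta=\zeta y$ for $y\in A'$. By commutant lifting \cite[Theorem 1.3.1]{Arv}, there is a representation $\rho_\infty$ of $A$, commuting with $\Pi$, with $\rho_\infty(a)\zeta=\zeta a$.

Put $L=(K\otimes H)\oplus L_\infty$. Extend $\Pi$ to $L$ by $x\mapsto1\otimes x$ on the first summand, and write $\rho$ for $\rho\oplus\rho_\infty$. The von Neumann algebras $\cA=\Pi(A')'$ and $\cB=\Pi(B')'$ both contain $\rho(A)$. Two applications of \eqref{comm} give $\delta(\cA,\cB)<\kappa$.

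The projection $p=\zeta\zeta^*$ lies in $\cA\cap\rho(A)'$. Take a self-adjoint $x\in\cB$ within $\kappa/2$ of $p$. A weak cluster point of $(\cE_n(x))_n$ lies in $\cB\cap\rho(A)'$ and is still within $\kappa/2$ of $p$. Lemma \ref{round} gives a projection $q\in\cB\cap\rho(A)'$ with $\angle(p,q)\le\beta$.

The path $\zeta\zeta_t^*\in\cA$ is central. So Proposition \ref{equiv} gives a central path $w_t\in\cB$ with $w_t^*w_t=q_t$ and $w_tw_t^*=q$. The isometry $\xi=w_0\xi_0$ has $\xi\xi^*=q$ and $\Pi(y)\xi=\xi y$ for $y\in B'$. Hence $\theta_\infty=\xi^*\rho(\cdot)\xi$ is a $*$-homomorphism into $B''$. The unitaries $u_t=\xi^*w_t\xi_t\in B''$ satisfy $u_t\theta(a)u_t^*\to\theta_\infty(a)$.

The operator $g=\xi^*\zeta$ is invertible, with $\|g^{-1}\|\le1/\cos\beta$. It commutes with $A'\cap B'$, and $\theta_\infty(a)g=ga$ for $a\in A$. In the polar decomposition $g=v|g|$ we therefore have $|g|\in A'$, $v\in(A\cup B)''$ and $\theta_\infty=\ad(v)|_A$.

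Now suppose that $\dcb(B,A)<1$. Then $\delta(A',B')<1$ by \eqref{comm}, so $E(B')=A'$ by \eqref{onto}. Write $E|_{B'}=T+R$, where $T,R:B'\to A'$ are given by
\[
T(y)=\zeta^*q\Pi(y)\zeta=g^*yg,\qquad R(y)=\zeta^*(1-q)\Pi(y)(1-q)\zeta.
\]
We have $\|T(y)\|\ge\cos^2\beta\,\|y\|$ and $\|R(y)\|\le\sin^2\beta\,\|y\|$. Since $\beta<\pi/4$, the operators $T+sR$, $0\le s\le1$, are uniformly bounded below. The one with $s=1$ is onto, so $T$ is onto by the method of continuity. Thus $g^*B'g=A'$. This gives $v^*B'v=A'$, and so $vA''v^*=B''$.
\end{proof}

The next lemma replaces the Kaplansky density theorem of \cite[Section 3]{CSSWW}, with a path in place of a spectral gap. The proof combines an algebra of strongly convergent sequences, as in \cite{HKW}, with the Connes--Higson construction \cite{CH}.

\begin{lemma}\label{kap}
Let $H$ be separable, let $I_H\in B$, and let $(w_s)_{0\le s\le1}$ be a norm-continuous path of unitaries in $N=B''$ with $w_0=1$. Let $Y\subseteq B$ be finite, with $\|[w_s,y]\|<\vp$ for all $s$ and all $y\in Y$. Then $w_1$ is in the $*$-strong closure of the unitaries $z\in B$ which satisfy $\|[z,y]\|<\vp$ for $y\in Y$.
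\end{lemma}

\begin{proof}
Let $\mathcal D\supseteq B$ be the $\Cs$-algebra of $*$-strongly convergent sequences in $B$. The limit map $\pi:\mathcal D\to N$ is onto by Kaplansky's theorem. Let $(e_\lambda)_{\lambda\in\Lambda}$ be a quasicentral approximate unit for $\ker\pi$. In $\mathcal Q=\ell^\infty(\Lambda,\mathcal D)/c_0(\Lambda,\mathcal D)$, the positive contraction $e=(1-e_\lambda)_\lambda$ commutes with $\mathcal D$ and annihilates $\ker\pi$. So there is a $*$-homomorphism
\[
\Phi:C_0((0,1],N)\to\mathcal Q,\qquad\Phi(f\otimes\pi(x))=f(e)x.
\]
The unitary $Z=1+\Phi(w-1)$ satisfies $[Z,y]=\Phi([w,y])$, which has norm less than $\vp$ for $y\in Y$. The map induced by $\pi$ sends $e$ to $1$, and hence sends $Z$ to $w_1$.

By polar decomposition, we may represent $Z$ by unitaries $Z_\lambda\in\mathcal D$. Then $\|\pi(Z_\lambda)-w_1\|\to0$, and eventually $\|[Z_\lambda,y]\|<\vp$ for $y\in Y$. The terms of the sequences $Z_\lambda$ are the required unitaries.
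\end{proof}

The second half of the next proof is a back-and-forth argument of the kind used in \cite{KOS}.

\begin{proposition}\label{spatial}
Let $H$ be separable, and let $A$ and $B$ contain $I_H$, with $A$ separable and $A\subseteq B''$. Suppose that $(U_t)_{t\ge0}$ is a norm-continuous path of unitaries in $B''$ such that, for each $a\in A$, the norm limit $\alpha(a)=\lim_tU_taU_t^*$ exists and lies in $B$. Then there is a unitary $u\in B''$ such that $\ad(u)|_A$ maps into $B$ and is approximately unitarily equivalent to $\alpha$ in $B$. If $\alpha(A)=B$ and $A''=B''$, then $u$ can be chosen with $uAu^*=B$.
\end{proposition}

\begin{proof}
Fix a complete metric for the $*$-strong topology on the unitary group of $H$, and a dense sequence $(a_j)$ in $A$. Put $b_j=\alpha(a_j)$. As $s,t\to\infty$, we have $[U_sU_t^*,b]\to0$ for $b\in\alpha(A)$, and $[U_t^*U_s,a]\to0$ for $a\in A$.

Choose $t_n\uparrow\infty$ with $\|[U_{t_n}U_t^*,b_j]\|<2^{-n}$ for $t\ge t_n$ and $j\le n$. We construct unitaries $z_n\in B$, starting from $z_1=1$, and put $V_n=z_nU_{t_n}$. By Lemma \ref{kap}, there are unitaries $y_n\in B$ arbitrarily $*$-strongly close to $U_{t_n}U_{t_{n+1}}^*$, with $\|[y_n,b_j]\|<2^{-n}$ for $j\le n$. Put $z_{n+1}=z_ny_n$, choosing $y_n$ so that $V_{n+1}$ is within $2^{-n}$ of $V_n$ in the metric. Then $V_n$ converges $*$-strongly to a unitary $u\in B''$, and $\ad(z_n)\alpha$ converges pointwise in norm. Since $\|V_naV_n^*-z_n\alpha(a)z_n^*\|\to0$, its limit is $\ad(u)|_A$.

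Now suppose that $\alpha(A)=B$ and $A''=B''$. We construct instead $V_n=z_nU_{t_n}z'_n$, with unitaries $z_n\in B$ and $z'_n\in A$, starting from $z_1=z_1'=1$. Define
\[
Y_n=\begin{cases}\{b_j,\ z_n^*b_jz_n:j\le n\},&n\text{ even},\\ \{a_j,\ z'_na_jz_n'^*:j\le n\},&n\text{ odd}.\end{cases}
\]
We require $t_n$ to be so large that, for $t\ge t_n$, the unitary $U_{t_n}U_t^*$ ($n$ even) or $U_t^*U_{t_n}$ ($n$ odd) commutes with $Y_n$ to within less than $2^{-n}$.

For even $n$, put $z_{n+1}=z_ny_n$ and $z'_{n+1}=z'_n$, where $y_n\in B$ approximates $U_{t_n}U_{t_{n+1}}^*$. For odd $n$, put $z_{n+1}=z_n$ and $z'_{n+1}=y_nz'_n$, where $y_n\in A$ approximates $U_{t_{n+1}}^*U_{t_n}$. The set $Y_{n+1}$ does not depend on $y_n$, so we can choose $t_{n+1}$ first. Lemma \ref{kap} then provides a unitary $y_n$ which commutes with $Y_n$ to within $2^{-n}$ and puts $V_{n+1}$ within $2^{-n}$ of $V_n$.

Again $V_n\to u$. The maps $\ad(z_n)$ and their inverses converge pointwise on $B$, giving an approximately inner automorphism $\mu$. Similarly, $\ad(z'_n)$ converges to an approximately inner automorphism $\mu'$ of $A$. Then $\ad(u)|_A=\mu\alpha\mu'$, which has the required properties.
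\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If $\dcb(A,B)=0$, take $u=I_H$. Otherwise choose $\kappa$ with $\dcb(A,B)<\kappa<\min(1,1.1\,\dcb(A,B))$, and take $\theta$, $v$ and $u_t$ from Propositions \ref{exist} and \ref{vN}. Apply Proposition \ref{spatial} to $vAv^*$ and $U_t=u_t^*$. Composing with $v$ gives the first assertion.

If also $\dcb(B,A)<1$, then $B$ is separable and nuclear by Lemma \ref{transfer}, and $vA''v^*=B''$. Take $z_t$ from Proposition \ref{iso}, and apply the second part of Proposition \ref{spatial} with $U_t=z_tu_t^*$.

In both cases $\ad(u)|_A$ is approximately unitarily equivalent to $\theta$ in $B$. If $\kappa\le1/2$, then Lemma \ref{estimate} gives the estimate, after we multiply $u$ on the left by a unitary of $B$. If $\kappa>1/2$, then $5\,\dcb(A,B)>2$ and the estimate is automatic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Replace $H$ by $H\oplus\mathbb C$, with $A$ and $B$ acting as zero on $\mathbb C$, and put $\gamma=\delta(A,B)$. By Lemma \ref{cb},
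\[
\dcb(A^1,B^1)\le\sqrt{1-(1-4\gamma^2)^2}.
\]
This bound is less than $1$ and at most $3\gamma$. If $\delta(B,A)<1/2$, then $\delta(B^1,A^1)\le2\delta(B,A)<1$. In that case $B$ is separable and nuclear by Lemma \ref{transfer}, and Lemma \ref{cb} gives $\dcb(B^1,A^1)<1$.

Apply Theorem \ref{B} to $A^1$ and $B^1$. The unitary commutes with the projection onto $\mathbb C$. The algebras $A$ and $B$ consist of the elements of $A^1$ and $B^1$ which vanish on $\mathbb C$. So the restriction of the unitary to $H$ has the required properties.

For optimality, let $A=\mathbb C\chi_{[1/2,1]}$ and $B=C_0(0,1]$ act on $L^2[0,1]$. The identity function is at distance $1/2$ from $\chi_{[1/2,1]}$, so $\delta(A,B)\le1/2$. But $B$ contains no non-zero projection.
\end{proof}

\begin{remark}
(i) If both algebras contain $I_H$, then the same argument, using the unital case of Lemma \ref{cb}, allows $1/2$ to be replaced by $1/\sqrt2$ in the hypotheses of Theorem \ref{A}.

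(ii) For arbitrary $H$, Theorems \ref{A} and \ref{B} still give an abstract embedding or isomorphism, with the same estimates. In the one-sided case we may replace $B$ by a separable subalgebra, and in the two-sided case $B$ is separable by Lemma \ref{transfer}. We then represent $\Cs(A,B)$ faithfully on a separable space.
\end{remark}

\section{Counterexamples}\label{Ex}

Let $F$ be the free group on $g_1,g_2,\dots$, with left and right regular representations $\lambda$ and $\lambda'$. Pytlik and Szwarc \cite{PS} constructed representations $\sigma_z$ of $F$ on $\ell^2(F)$, for $|z|<1$, with the following properties. Each $\sigma_z(g)$ is holomorphic in $z$, and $\sup_g\|\sigma_z(g)\|$ is locally bounded. The representation $\sigma_t$ is unitary for real $t$, and $\sigma_0=\lambda$. Finally, $\sigma_z(g)-\lambda(g)$ has finite rank, and $\langle\sigma_z(g_i)\delta_e,\delta_e\rangle=z$.

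By Cauchy's estimate, the unitaries $W_t=\sum_{g}e_{g,g}\otimes\sigma_t(g)$ form a Lipschitz path for $0\le t\le1/2$. Conjugation by $W_t$ sends $\lambda(g)\otimes1$ to $\lambda(g)\otimes\sigma_t(g)$. The algebra $\Cs_r(F)+\KK(\ell^2(F))$ is separable and exact, so it has a unital embedding $j$ into $\Ot$ \cite{KP}. We obtain injective $*$-homomorphisms
\[
\pi_t:\Cs_r(F)\to\Cs_r(F)\otimes\Ot,\qquad\pi_t(\lambda(g))=\lambda(g)\otimes j(\sigma_t(g)),
\]
and a constant $C$ with $\|\pi_s-\pi_t\|_\cb\le C|s-t|$. Fix a state $\omega$ on $\Ot$ such that $\omega\circ j$ is the vector state of $\delta_e$. Fell absorption and Leinert's inequality give, for any unitary representation $\varrho$ of $F$,
\begin{equation}\label{leinert}
\Big\|\sum_{i=1}^m\lambda(g_i)\otimes\varrho(g_i)\Big\|=\Big\|\sum_{i=1}^m\lambda(g_i)\Big\|\le2\sqrt m.
\end{equation}

\begin{lemma}\label{nuc}
The map $\pi_0$ is nuclear.
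\end{lemma}

\begin{proof}
By \cite[Corollary 3.8.8]{BO}, it suffices to show that, for each unital $\Cs$-algebra $R$, the map
\[
\pi_0\otimes\id_R:\Cs_r(F)\odot R\to(\Cs_r(F)\otimes\Ot)\otimes_{\max}R
\]
is continuous for the minimal norm. As $\Ot$ is nuclear, the target is $(\Cs_r(F)\otimes_{\max}R)\otimes\Ot$. So the range lies in $(\Cs_r(F)\otimes_{\max}R)\otimes\Cs_r(F)$. Represent the first factor faithfully. The unitary $\sum_g\lambda(g)\otimes e_{g,g}$ commutes with $R$ and conjugates $1\otimes\lambda(g)$ to $\lambda(g)\otimes\lambda(g)$. This proves the required continuity.
\end{proof}

For a unital $*$-homomorphism $\pi:D\to P$, let $\nu(\pi)$ be the infimum of the numbers $r$ with the following property: for each finite subset $X$ of the unit ball of $D$, there is a nuclear ucp map $\phi:D\to P$ with $\|\phi(x)-\pi(x)\|\le r$ for $x\in X$. The number $\nu(\pi)$ is unchanged by composition with automorphisms. It is lower semicontinuous for pointwise norm convergence, and $|\nu(\pi)-\nu(\pi')|\le\|\pi-\pi'\|$.

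Put $D=\Cs_r(F)\otimes\Ot$, $P=\Cs_r(F)\otimes\Ot\otimes\Ot$, $\hat\pi_t=\pi_t\otimes\id_{\Ot}$ and $\nu_t=\nu(\hat\pi_t)$. In the exact algebra $c(P)$ of convergent sequences in $P$, define
\[
A_t=\{(x_n)\in c(P):\lim x_n\in\hat\pi_t(D)\}.
\]

\begin{lemma}\label{invariant}
The function $t\mapsto\nu_t$ is continuous, with $\nu_0=0$ and $\nu_t\ge t$. If $A_s\cong A_t$, then $\nu_s=\nu_t$.
\end{lemma}

\begin{proof}
Continuity is clear, and $\nu_0=0$ by Lemma \ref{nuc}. Let $\phi:D\to P$ be nuclear and ucp, and within $r$ of $\hat\pi_t$ on $\lambda(g_i)\otimes1$ for $i\le m$. Then $\psi(x)=(\id\otimes\omega\otimes\omega)\phi(x\otimes1)$ is a nuclear ucp map on $\Cs_r(F)$, with $\|\psi(\lambda(g_i))-t\lambda(g_i)\|\le r$. By nuclearity, $x\otimes y\mapsto\psi(x)y$ is contractive on $\Cs_r(F)\otimes\Cs(\lambda'(F))$. So \eqref{leinert} gives
\[
m(t-r)\le\Big|\sum_{i=1}^m\langle\psi(\lambda(g_i))\lambda'(g_i)\delta_e,\delta_e\rangle\Big|\le2\sqrt m.
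\]
Letting $m\to\infty$ proves that $\nu_t\ge t$.

The algebra $P$ is simple, so the minimal central projections of $A_t$ are the coordinate projections. An isomorphism $\alpha:A_s\to A_t$ therefore has the form $\alpha(x)_n=\alpha_n(x_{k(n)})$, where $k$ is a permutation and the $\alpha_n$ are automorphisms of $P$. It induces an automorphism $\mu$ of the quotient $D$ by the null sequences. Applying $\alpha$ to constant sequences gives $\alpha_n\hat\pi_s\to\hat\pi_t\mu$ pointwise. Hence $\nu_t\le\nu_s$, and equality follows by symmetry.
\end{proof}

In particular $A_t\not\cong A_0$ for $t>0$. To obtain simple algebras we use an inductive limit in the style of \cite{Dad}. We recover $A_t$ from it with a Kazhdan projection, and finish with a countability argument in the spirit of \cite{Con}.

\begin{proof}[Proof of Theorem \ref{C}(1)]
Let $\Gamma=SL_3(\mathbb Z)$. This group has property (T), and $G=\Cs_r(\Gamma)$ is exact and has a unique tracial state $\operatorname{tr}$ \cite{BCH}. Write $l_g$ for the canonical unitaries of $G$. Put $R=c(P)\otimes G$ and $R_t=A_t\otimes G$. Thus $R_t$ consists of the convergent sequences in $P\otimes G$ whose limit is in the range of $\hat\pi_t\otimes\id$.

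Given a contraction in $\MM_k(R_s)$ with limit $(\hat\pi_s\otimes\id)(y)$, replace a distant tail by the constant $(\hat\pi_t\otimes\id)(y)$. This shows that $d_\cb(R_s,R_t)\le C|s-t|$.

Every $R_t$ contains the copy $O$ of $\Ot$ formed by the constant sequences in the last factor of $P$. Choose a unital embedding $\iota:R\to O$ \cite{KP}. The map $x\mapsto\operatorname{diag}(x,\iota(x))$ sends $R$ into $\MM_2(R)$, and $R_t$ into $\MM_2(R_t)$. Its amplifications define
\[
S_t=\varinjlim\MM_{2^n}(R_t)\subseteq S=\varinjlim\MM_{2^n}(R).
\]
These algebras are separable and exact, they share their unit, and $d_\cb(S_s,S_t)\le C|s-t|$. Since $O$ is simple and unital, each non-zero element becomes full at the next stage. So $S_t$ is simple. Represent $S$ faithfully and unitally on a separable Hilbert space.

We claim that $A_t$ is isomorphic to a corner of $S_t\otimes_{\max}G$. Let $p\in R_t\otimes_{\max}G$ be the image of the Kazhdan projection under the representation $g\mapsto(1\otimes l_g)\otimes l_g$. It commutes with $A_t$. Suppressing the factor $A_t$, we have $p(l_g\otimes l_h)p=p(l_{gh^{-1}}\otimes1)p$. The map $x\mapsto p(x\otimes1)p$ on $G$ is completely positive and invariant under conjugation by $\Gamma$. By uniqueness of the trace, it is $x\mapsto\operatorname{tr}(x)p$. Hence
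\[
p(R_t\otimes_{\max}G)p=A_tp.
\]
Represent $A_t$ faithfully, and let the two copies of $G$ act on $\ell^2(\Gamma)$ from the left and the right. This shows that $a\mapsto ap$ is injective on $A_t$.

The map $\iota\otimes\id$ factors through $O\otimes_{\max}G=O\otimes G$. There our representation of $\Gamma$ is a multiple of the regular one, by Fell absorption, so $(\iota\otimes\id)(p)=0$. Thus the connecting maps of
\[
S_t\otimes_{\max}G=\varinjlim\MM_{2^n}(R_t\otimes_{\max}G)
\]
send $p$ to $\operatorname{diag}(p,0,\dots,0)$ and act as the identity on its corner. This proves the claim.

A separable $\Cs$-algebra has only countably many equivalence classes of projections. By the claim and Lemma \ref{invariant}, each isomorphism class of the algebras $S_t$ accounts for only countably many values $\nu_t$. For $\vp\le1/2$, the values $\nu_t$ with $t\le\vp$ include all of $[0,\vp]$. So continuum many classes occur.
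\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(2)]
By Haagerup and Thorbj{\o}rnsen \cite{HT}, there are representations $\varrho_n:F\to U(k_n)$ with $\|\varrho_n(x)\|\to\|\lambda(x)\|$ for $x\in\mathbb CF$. Let $T\subseteq\prod\MM_{k_n}$ be generated by $\bigoplus\MM_{k_n}$ and the unitaries $(\varrho_n(g))_n$. The quotient map
\[
Q:T\otimes\Ot\to\Cs_r(F)\otimes\Ot
\]
has the nuclear kernel $\bigoplus\MM_{k_n}\otimes\Ot$. Put $B_t=Q^{-1}(\pi_t(\Cs_r(F)))$. Replacing distant tails as before gives $d_\cb(B_s,B_t)\le C|s-t|$.

An extension of exact algebras is exact if and only if it is locally split \cite[Theorem 10.2.4]{BO}. By Lemma \ref{nuc} and the Choi--Effros theorem, $\pi_0$ has a ucp lift, so $B_0$ is exact.

Suppose that $B_t$ is exact, and fix $m$. Then $\pi_t$ has a ucp lift on the operator system spanned by $1$ and the $\lambda(g_i)^{\pm1}$, $i\le m$. Take its $n$th coordinate and apply $\id\otimes\omega$. This gives ucp maps $s_n$ into $\MM_{k_n}$ with $\|s_n(\lambda(g_i))-t\varrho_n(g_i)\|\to0$. By \eqref{leinert},
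\[
tm=\lim_n\Big\|\sum_{i=1}^ms_n(\lambda(g_i))\otimes\overline{\varrho_n(g_i)}\Big\|\le2\sqrt m.
\]
Since $m$ is arbitrary, $t=0$.
\end{proof}

\begin{remark}
Embed $B_0$ unitally in $\Ot$. Both factors embed in the full amalgamated free product $(T\otimes\Ot)*_{B_0}\Ot$ \cite{Bla}, and there $\dcb(B_t,\Ot)\le Ct$. For $t>0$, the algebra $B_t$ does not embed in $\Ot$. So the nuclearity hypothesis in Theorem \ref{A}(1) cannot be moved from $A$ to $B$.
\end{remark}

The last example adapts the classical argument that $C[0,1]$ is not complemented in a space of functions with a dense set of jumps; compare \cite{FS}.

\begin{proof}[Proof of Theorem \ref{C}(3)]
Fix $0<\vp<1$, and let $r\in\MM_2$ be the rotation through $\vp$. Let $Z=\bigotimes_{n\ge1}\MM_2$, and enumerate the rationals in $(0,1)$ as $(q_n)$. For $x\in[0,1]$, let $\chi_x$ be the product automorphism of $Z$ which is $\ad(r)$ on the factors with $q_n<x$, and the identity on the others. In the point-norm topology, $x\mapsto\chi_x$ is left continuous and has right limits $\chi_{x+}$. The automorphisms $\chi_x$ and $\chi_{x+}$ differ in at most one factor, so $\|\chi_{x+}-\chi_x\|\le2\vp$. Put
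\[
A=C([0,1],Z),\qquad B=\{x\mapsto\chi_x(f(x)):f\in A\}.
\]
Let $f\in A$ be a contraction and $\eta>0$. Near any point, each of the functions $x\mapsto\chi_x^{\pm1}(f(x))$ stays within $2\vp+\eta$ of its value at that point. By a partition of unity, each is within $2\vp+\eta$ of a continuous contraction. Hence $d(A,B)\le2\vp$.

Let $\varphi$ be the product of the vector states of the first basis vector, and let $H_0$ be its separable GNS space. Restricting to the $n$th factor gives
\begin{equation}\label{jump}
\|\varphi\circ\chi_{q_n}-\varphi\circ\chi_{q_n+}\|\ge2\sin\vp.
\end{equation}
Let $A$ and $B$ act fibrewise on $H=\bigoplus_{x\in[0,1]}H_0$, and suppose that $UAU^*=B$ for a unitary $U$.

Both algebras have centre $C[0,1]$, whose joint eigenspaces are the summands of $H$. So $U$ permutes the summands. Let $U_x$ be its component mapping onto the summand at $x$. Then $U_xZU_x^*=Z$. Applying $\ad(U)$ to constant functions shows that the automorphisms $\alpha_x=\chi_x^{-1}\circ\ad(U_x)$ of $Z$ are point-norm continuous in $x$.

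The states $\varphi_x=\varphi\circ\chi_x\circ\alpha_x$ are vector states on $H_0$, so they form a norm-separable set. By Baire's theorem there is a set $Y$, dense in some open interval, with $\|\varphi_x-\varphi_y\|\le\sin\vp$ for $x,y\in Y$. Take $q_n$ in that interval, and let $x\uparrow q_n$ and $y\downarrow q_n$ through $Y$. In the weak$^*$ limit we obtain
\[
\|(\varphi\circ\chi_{q_n}-\varphi\circ\chi_{q_n+})\circ\alpha_{q_n}\|\le\sin\vp,
\]
which contradicts \eqref{jump}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Arv} W. Arveson, \emph{Subalgebras of $C^*$-algebras}, Acta Math. 123 (1969).
\bibitem{BCH} M. Bekka, M. Cowling and P. de la Harpe, \emph{Some groups whose reduced $C^*$-algebra is simple}, Publ. Math. IH\'ES 80 (1994).
\bibitem{Bla} B. Blackadar, \emph{Weak expectations and nuclear $C^*$-algebras}, Indiana Univ. Math. J. 27 (1978).
\bibitem{BO} N. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.
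\bibitem{CC} M.-D. Choi and E. Christensen, \emph{Completely order isomorphic and close $C^*$-algebras need not be $*$-isomorphic}, Bull. London Math. Soc. 15 (1983).
\bibitem{C77} E. Christensen, \emph{Perturbation of operator algebras}, Invent. Math. 43 (1977).
\bibitem{C77b} E. Christensen, \emph{Perturbations of operator algebras II}, Indiana Univ. Math. J. 26 (1977); \emph{Extensions of derivations II}, Math. Scand. 50 (1982).
\bibitem{C80} E. Christensen, \emph{Near inclusions of $C^*$-algebras}, Acta Math. 144 (1980).
\bibitem{CS} E. Christensen and A. Sinclair, \emph{Module mappings into von Neumann algebras and injectivity}, Proc. London Math. Soc. 71 (1995).
\bibitem{CSSWW} E. Christensen, A. Sinclair, R. Smith, S. White and W. Winter, \emph{Perturbations of nuclear $C^*$-algebras}, Acta Math. 208 (2012); arXiv:0910.4953.
\bibitem{Con} A. Connes, \emph{A factor of type $\mathrm{II}_1$ with countable fundamental group}, J. Operator Theory 4 (1980).
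\bibitem{CH} A. Connes and N. Higson, \emph{D\'eformations, morphismes asymptotiques et $K$-th\'eorie bivariante}, C. R. Acad. Sci. Paris 311 (1990).
\bibitem{Dad} M. Dadarlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math. 122 (2000).
\bibitem{DK} C. Davis and W. Kahan, \emph{The rotation of eigenvectors by a perturbation III}, SIAM J. Numer. Anal. 7 (1970).
\bibitem{FS} C. Foia\c{s} and I. Singer, \emph{Points of diffusion of linear operators and almost diffuse operators in spaces of continuous functions}, Math. Z. 87 (1965).
\bibitem{Haa} U. Haagerup, \emph{All nuclear $C^*$-algebras are amenable}, Invent. Math. 74 (1983).
\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. 162 (2005).
\bibitem{HKW} I. Hirshberg, E. Kirchberg and S. White, \emph{Decomposable approximations of nuclear $C^*$-algebras}, Adv. Math. 231 (2012).
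\bibitem{J} B. Johnson, \emph{A counterexample in the perturbation theory of $C^*$-algebras}, Canad. Math. Bull. 25 (1982).
\bibitem{KK} R. Kadison and D. Kastler, \emph{Perturbations of von Neumann algebras I}, Amer. J. Math. 94 (1972).
\bibitem{KP} E. Kirchberg and N. C. Phillips, \emph{Embedding of exact $C^*$-algebras in the Cuntz algebra $\mathcal O_2$}, J. Reine Angew. Math. 525 (2000).
\bibitem{KOS} A. Kishimoto, N. Ozawa and S. Sakai, \emph{Homogeneity of the pure state space of a separable $C^*$-algebra}, Canad. Math. Bull. 46 (2003).
\bibitem{O1} OpenAI, \emph{Universal strong Kadison--Kastler stability}, preprint, September 2026, github.com/openai/math.
\bibitem{O2} OpenAI, \emph{Close separable $C^*$-algebras without spatial conjugacy}, preprint, October 2026, github.com/openai/math.
\bibitem{Pis} G. Pisier, \emph{The operator Hilbert space OH, complex interpolation and tensor norms}, Mem. Amer. Math. Soc. 122 (1996).
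\bibitem{PS} T. Pytlik and R. Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. 157 (1986).
\bibitem{Ror} M. R{\o}rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.
\bibitem{Sz} G. Szab\'o, \emph{On a categorical framework for classifying $C^*$-dynamics up to cocycle conjugacy}, J. Funct. Anal. 280 (2021).
\end{thebibliography}

\end{document}
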